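\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Cn}{\mathscr{C}_n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Av}{\mathsf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diff}{\,\mathrm{d}}

\begin{document}

\title{Rademacher type and Talagrand type coincide}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Cn=\{-1,1\}^n$ carry the uniform measure $\sigma_n$. We prove that Talagrand's $L_1-L_2$ influence inequality holds, with no loss, for functions with values in any Banach space of Rademacher type $2$. This removes the doubly logarithmic factor from a theorem of Cordero-Erausquin and Eskenazis. More generally, if $E$ has Rademacher type $p\in(1,2]$, then every $f:\Cn\to E$ satisfies
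$$\|f-\E_{\sigma_n}f\|_{L_p(\sigma_n;E)}^p\le C_p\,T_p(E)^p\sum_{i=1}^n\|\partial_if\|^p_{L_p(\log L)^{-1}(\sigma_n;E)},$$
and the Orlicz norm on the right is optimal. The proof uses an adaptive random restriction in which each coordinate is revealed at its own speed. By a separate short argument, we show that the metric form of this inequality holds in every metric space for $p=1$ and in every CAT(0) space for $p=2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Write $\sigma_n$ for the uniform probability measure on the hypercube $\Cn=\{-1,1\}^n$ and put $[n]=\{1,\ldots,n\}$. Given a Banach space $(E,\|\cdot\|_E)$ and $f:\Cn\to E$, we denote by $\E_{\sigma_n}f$ the mean of $f$, by $\|f\|_{L_p(\sigma_n;E)}$ the $L_p(\sigma_n)$ norm of $\|f\|_E$, and we set
$$\partial_if(x)=\tfrac12\big(f(x)-f(x^{\oplus i})\big),$$
where $x^{\oplus i}$ is $x$ with its $i$-th sign reversed. For $p\in[1,2]$, let $T_p(E)$ be the least $T\in[0,\infty]$ such that
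$$\int_{\Cn}\Big\|\sum_{i=1}^nx_iz_i\Big\|_E^p\diff\sigma_n(x)\le T^p\sum_{i=1}^n\|z_i\|_E^p$$
for all $n\in\N$ and $z_1,\ldots,z_n\in E$. The space $E$ has Rademacher type $p$ if $T_p(E)<\infty$. Ivanisvili, van Handel and Volberg \cite{IVV20} solved a problem of Enflo by showing that this linear condition implies the nonlinear Poincar\'e inequality
\begin{equation}\label{eq:ivv}
\|f-\E_{\sigma_n}f\|_{L_p(\sigma_n;E)}^p\le C\,T_p(E)^p\sum_{i=1}^n\|\partial_if\|_{L_p(\sigma_n;E)}^p,
\end{equation}
where $C$ is a universal constant.

For scalar functions and $p=2$, Talagrand \cite{Tal94} found that each summand in \eqref{eq:ivv} can be divided by a logarithmic factor:
\begin{equation}\label{eq:tal}
\mathrm{Var}_{\sigma_n}(f)\le C\sum_{i=1}^n\frac{\|\partial_if\|_{L_2(\sigma_n)}^2}{1+\log\big(\|\partial_if\|_{L_2(\sigma_n)}/\|\partial_if\|_{L_1(\sigma_n)}\big)}.
\end{equation}
Summands with $\partial_if\equiv0$ are read as zero. This inequality contains the theorem of Kahn, Kalai and Linial \cite{KKL88}. Cordero-Erausquin and Eskenazis \cite{CE23} asked whether Rademacher type also suffices for \eqref{eq:tal} and its Orlicz space refinements. We show that it does.

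\medskip
\noindent{\bf Asymptotic notation.} We write $a\lesssim b$ when $a\le Cb$ for a universal constant $C$. Subscripts, as in $\lesssim_p$, list the parameters on which $C$ may depend.

\subsection{Vector-valued influence inequalities}
Testing on linear functions shows that an $E$-valued version of \eqref{eq:tal} forces $E$ to have Rademacher type $2$. Under this assumption, \cite[Theorem~1]{CE23} gives \eqref{eq:tal} up to the factor
$$\max_{i\in[n]}\log\log\big(e+\|\partial_if\|_{L_2(\sigma_n;E)}/\|\partial_if\|_{L_1(\sigma_n;E)}\big),$$
and \cite[Theorem~2]{CE23} removes this factor under the strictly stronger assumption of martingale type $2$. Ivanisvili and Stone \cite{IS24} later proved the Kahn--Kalai--Linial inequality, in which all summands share one denominator, in every space of type $2$. They also obtained \eqref{eq:tal} with the logarithm replaced by $h(\log(\cdot))$ for any nondecreasing $h$ with $0<\int_1^\infty h(t)t^{-2}\diff t<\infty$. This condition just excludes $h(t)=t$.

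\begin{theorem}[Talagrand's inequality under Rademacher type 2]\label{thm:l1l2}
For every Banach space $E$ of Rademacher type $2$, every $n\in\N$ and every $f:\Cn\to E$,
\begin{equation}\label{eq:l1l2}
\|f-\E_{\sigma_n}f\|_{L_2(\sigma_n;E)}^2\lesssim T_2(E)^2\sum_{i=1}^n\frac{\|\partial_if\|_{L_2(\sigma_n;E)}^2}{1+\log\big(\|\partial_if\|_{L_2(\sigma_n;E)}/\|\partial_if\|_{L_1(\sigma_n;E)}\big)}.
\end{equation}
\end{theorem}

The dependence on $T_2(E)$ is sharp for every $E$, again by linear functions. For instance, the best constant for $E=\ell_q$, $q\ge2$, has order $q$, while the bound in \cite{CE23} is of order $q^2$.

\subsection{Inequalities involving Orlicz norms}
For a nondecreasing $\psi:[0,\infty)\to[0,\infty)$ with $\psi(0)=0$ and a function $h\ge0$ on a probability space $(\Omega,\mu)$, let
$$\|h\|_{L_\psi(\mu)}=\inf\Big\{\lambda>0:\ \int_\Omega\psi(h/\lambda)\diff\mu\le1\Big\}.$$
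We put $\psi_{p,\delta}(t)=t^p\log^{-\delta}(e+t)$ and denote the corresponding functional by $\|\cdot\|_{L_p(\log L)^{-\delta}(\mu)}$. For $p>1$ it is equivalent to the norm defined by any Young function that agrees with $\psi_{p,\delta}$ near infinity. For $E$-valued functions it is applied to the pointwise norm.

Suppose that $E$ has Rademacher type $p\in(1,2]$. It was shown in \cite{CE23} that the $L_p$ norms on the right of \eqref{eq:ivv} can be replaced by $L_p(\log L)^{-\delta}$ norms for every $\delta<p/2$, and \cite[Question~1]{CE23} asks about $\delta=p/2$. Areshidze \cite{Are26} recently reached every $\delta<1$. This answers the question for $p<2$, and leaves the endpoint $\delta=1$ open for every $p\in(1,2]$. Our main result is this endpoint.

\begin{theorem}[The endpoint Orlicz inequality]\label{thm:orlicz}
Let $p\in(1,2]$. For every Banach space $E$ of Rademacher type $p$, every $n\in\N$ and every $f:\Cn\to E$,
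\begin{equation}\label{eq:orlicz}
\|f-\E_{\sigma_n}f\|_{L_p(\sigma_n;E)}^p\lesssim_pT_p(E)^p\sum_{i=1}^n\|\partial_if\|^p_{L_p(\log L)^{-1}(\sigma_n;E)}.
\end{equation}
\end{theorem}

The proofs in \cite{CE23,IS24,Are26} under Rademacher type estimate the contribution of each noise level and then apply the triangle inequality. A part of $\partial_if$ that lives on a set of measure $e^{-2^k}$ contributes at noise level $2^{-k}$, so the scales $k$ get added in $\ell_1$ rather than in $\ell_p$. We make all scales contribute at the same time, so that \eqref{eq:ivv} adds them for us. To do this we reveal the coordinates of a random point in rounds, and we let the speed of coordinate $i$ depend on what the revealed coordinates say about $\|\partial_if\|_E$. The increments of the resulting martingale are geometrically summable. The process stops on a subcube where the right hand side has dropped by a constant factor, and this remainder is absorbed into the best constant.

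Non-adaptive random restrictions were used to prove \eqref{eq:tal} in \cite{KKKMS21}, and they are combined with type and hypercontractivity in \cite{Are26}. A pathwise approach to influence inequalities was developed in \cite{EG22}. To control the effect of adaptivity, we use the principle of Schramm and Steif \cite{SS10} that an algorithm which rarely reads any given bit learns little about functions of low degree.

\subsection{Talagrand metric spaces}
For a metric space $(\MM,d_\MM)$ and $f:\Cn\to\MM$, set $\mathfrak d_if(x)=\frac12d_\MM(f(x),f(x^{\oplus i}))$. Following \cite{CE23}, we say that $\MM$ has Talagrand type $(p,\psi)$ with constant $\tau$ if, for all $n\in\N$ and $f:\Cn\to\MM$,
\begin{equation}\label{eq:taltype}
\int_{\Cn\times\Cn}d_\MM\big(f(x),f(y)\big)^p\diff\sigma_{2n}(x,y)\le\tau^p\sum_{i=1}^n\|\mathfrak d_if\|^p_{L_\psi(\sigma_n)}.
\end{equation}
Talagrand type $(1,\psi_{1,1})$ was established for $L_1(\mu)$ in \cite{CE23}. Luo, Wang and Zhou \cite{LWZ26} extended this to noncommutative $L_1$ spaces, answering \cite[Question~2]{CE23}. Both proofs map the space into a Hilbert space. It turns out that no assumption on the target is needed. The same argument gives a positive answer to the strongest form of \cite[Question~4]{CE23}, on spaces of nonpositive curvature.

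\begin{theorem}[Metric influence inequalities]\label{thm:metric}
Every metric space has Talagrand type $(1,\psi_{1,1})$, and every $\mathrm{CAT}(0)$ space has Talagrand type $(2,\psi_{2,1})$. In both cases the constant is universal.
\end{theorem}

Together with a standard example, these theorems determine the Talagrand type of all Banach spaces.

\begin{corollary}\label{cor:equiv}
Let $p\in[1,2]$. A Banach space has Talagrand type $(p,\psi_{p,1})$ if and only if it has Rademacher type $p$. Moreover, if a metric space with at least two points has Talagrand type $(p,\psi)$, then $\liminf_{t\to\infty}\psi(t)/\psi_{p,1}(t)>0$.
\end{corollary}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects the tools. Theorems~\ref{thm:l1l2} and~\ref{thm:orlicz} are proved in Section~\ref{sec:type}, and Theorem~\ref{thm:metric} and Corollary~\ref{cor:equiv} in Section~\ref{sec:metric}. Section~\ref{sec:remarks} discusses what remains open. Statements from \cite{CE23} are numbered as in its arXiv version.

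\section{Some preliminary lemmas}\label{sec:prelim}

We use two results from the literature. The first is \eqref{eq:ivv}. It is stated in \cite[Theorem~1.1]{IVV20} with $\int\|f(x)-f(-x)\|_E^p\diff\sigma_n(x)$ on the left. To obtain \eqref{eq:ivv}, take independent uniform points $x,y$, apply that statement on the subcube of the coordinates where they differ, and use Jensen's inequality.

The second is Bonami's hypercontractive inequality \cite{Bon70}, in the following two forms (see \cite[Chapter~9]{OD14}). If $g:\Cn\to\R$ has the Walsh expansion $g(x)=\sum_{J\subseteq[n]}\widehat g(J)\prod_{u\in J}x_u$, then
\begin{equation}\label{eq:bonami}
\sum_{J\subseteq[n]}\rho^{|J|}\widehat g(J)^2\le\|g\|_{L_{1+\rho}(\sigma_n)}^2\quad(0\le\rho\le1),\qquad\quad\|g\|_{L_4(\sigma_n)}^2\le3^{\deg g}\|g\|_{L_2(\sigma_n)}^2.
\end{equation}

On any probability space, H\"older's inequality gives $\|g\|_{L_{2-\rho}}\le\|g\|_{L_1}^\gamma\|g\|_{L_2}^{1-\gamma}$ with $\gamma=\frac{\rho}{2-\rho}\ge\frac\rho2$. Thus, for $a,b\ge0$ and $\rho\in[0,1]$,
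\begin{equation}\label{eq:holder}
\|g\|_{L_2}\le b\quad\text{and}\quad\|g\|_{L_1}\le e^{-a}b\qquad\Longrightarrow\qquad\|g\|^2_{L_{2-\rho}}\le e^{-\rho a}b^2.
\end{equation}

It will be convenient to replace Orlicz norms by an atomic functional. Let $g\ge0$ be a function on a finite probability space $(\Omega,\mu)$. A \emph{decomposition} of $g$ is a finite sequence $(g_k,b_k)_{k=0}^K$ of functions $g_k\ge0$ and numbers $b_k\ge0$ with
\begin{equation}\label{eq:atoms}
g=\sum_{k=0}^Kg_k,\qquad\|g_k\|_{L_2(\mu)}\le b_k,\qquad\|g_k\|_{L_1(\mu)}\le e^{-2^{k+1}}b_k.
\end{equation}
Let $\Theta_\mu(g)$ be the infimum of $\sum_k2^{-k}b_k^2$ over all decompositions of $g$.

\begin{lemma}\label{lem:theta}
Let $g,h\ge0$ be functions on a finite probability space $(\Omega,\mu)$ and let $p\in[1,2]$. Then
\begin{enumerate}
\item[(i)] $\Theta_\mu(h^{p/2})\lesssim\|h\|^p_{L_p(\log L)^{-1}(\mu)}$;
\item[(ii)] $\Theta_\mu(g)\lesssim\|g\|_{L_2(\mu)}^2\big/\big(1+\log(\|g\|_{L_2(\mu)}/\|g\|_{L_1(\mu)})\big)$;
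\item[(iii)] $\|g\|_{L_1(\mu)}^2\le\int_0^1\|g\|^2_{L_{2-\rho}(\mu)}\diff\rho\lesssim\Theta_\mu(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By homogeneity, assume that $\int\psi_{p,1}(h)\diff\mu\le1$, and put $g=h^{p/2}$. Since $e+h\le(e+g)^2$, we have $\int\psi_{2,1}(g)\diff\mu\le2$. For $k\ge1$ let $\lambda_k=e^{2^{k+2}}$. As $\psi_{2,1}$ is increasing, $\mu\{g>\lambda_k\}\le2/\psi_{2,1}(\lambda_k)\le1/\lambda_k$. Take
$$g_0=g\one_{\{g\le\lambda_1\}},\quad b_0=e^2\|g_0\|_{L_2(\mu)},\qquad g_k=g\one_{\{\lambda_k<g\le\lambda_{k+1}\}},\quad b_k=\|g_k\|_{L_2(\mu)}\quad(k\ge1).$$
Then \eqref{eq:atoms} holds by Cauchy--Schwarz. On the support of $g_k$ we have $\log(e+g)\le2^{k+4}$, so $\sum_k2^{-k}b_k^2\lesssim\int\psi_{2,1}(g)\diff\mu\le2$.

(ii) Let $a=\log(\|g\|_{L_2(\mu)}/\|g\|_{L_1(\mu)})$ and use a single nonzero term. If $a<2$, take $g_0=g$ and $b_0=e^2\|g\|_{L_2(\mu)}$. Otherwise take $g_k=g$ and $b_k=\|g\|_{L_2(\mu)}$, where $k$ is the largest integer with $2^{k+1}\le a$.

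(iii) The first inequality is clear. For any decomposition, \eqref{eq:holder} gives $\|g\|_{L_{2-\rho}(\mu)}\le\sum_ke^{-\rho2^k}b_k$. Hence the integral is at most
\[\sum_{k,l}\frac{b_kb_l}{2^k+2^l}\le\sum_{k,l}2^{-|k-l|/2}\cdot2^{-k/2}b_k\cdot2^{-l/2}b_l\lesssim\sum_k2^{-k}b_k^2.\qedhere\]
\end{proof}

For $S\subseteq[n]$, let $\Av_Sg$ be the function obtained by averaging $g$ over the coordinates in $S$. The operator $\Av_S$ deletes the Walsh terms indexed by sets that meet $S$.

\begin{lemma}\label{lem:restriction}
Let $S$ be a random set that contains the elements of $[n]$ independently, each with probability at least $\rho$. If $g:\Cn\to\R$ satisfies $\|g\|_{L_2(\sigma_n)}\le b$ and $\|g\|_{L_1(\sigma_n)}\le e^{-a}b$, where $a\ge0$, then
$$\E\|\Av_Sg\|^2_{L_2(\sigma_n)}\le e^{-\rho a}b^2.$$
\end{lemma}

\begin{proof}
The left hand side equals $\sum_J\Pp\{J\cap S=\varnothing\}\widehat g(J)^2\le\sum_J(1-\rho)^{|J|}\widehat g(J)^2$. Now apply \eqref{eq:bonami} and \eqref{eq:holder}.
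\end{proof}

A \emph{decision tree} reads coordinates of $x\in\Cn$ one at a time, and decides which coordinate to read next, or whether to stop, from the values already read. Its leaves partition $\Cn$ into subcubes. The next lemma is in the spirit of \cite{OSSS05,SS10}.

\begin{lemma}\label{lem:tree}
Let $x$ be uniform on $\Cn$. Given a decision tree, let $B(x)$ be the set of coordinates that it reads and let $\mathscr G$ be the $\sigma$-algebra generated by its leaves. Then, for every $R\subseteq[n]$ and $g:\Cn\to\R$,
$$\E\Big[\E\big[g(x)-\Av_Rg(x)\,\big|\,\mathscr G\big]^2\Big]\le\sum_{u\in R}\E\big[\one_{\{u\in B(x)\}}\,\partial_ug(x)^2\big].$$
\end{lemma}

\begin{proof}
Consider a second tree, which first reads all coordinates outside $R$ and then follows the given tree, skipping coordinates that are already known. Its leaves generate a $\sigma$-algebra $\mathscr G'\supseteq\mathscr G$, so it suffices to bound the second moment of $\E[g(x)|\mathscr G']-\Av_Rg(x)$. The martingale formed by the averages of $g$ over the successive subcubes of the second tree equals $\Av_Rg(x)$ after the first phase. From then on, exactly the coordinates in $R\cap B(x)$ are read. Reading $u$ changes the martingale by plus or minus the average of $y\mapsto y_u\partial_ug(y)$ over the current subcube. The square of this increment is at most the average of $(\partial_ug)^2$ over that subcube, and the increments are orthogonal.
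\end{proof}

\section{Influence inequalities under Rademacher type}\label{sec:type}

By parts (i) and (ii) of Lemma~\ref{lem:theta}, Theorems~\ref{thm:l1l2} and~\ref{thm:orlicz} both follow from the next statement.

\begin{theorem}\label{thm:theta}
Let $p\in(1,2]$. For every Banach space $E$ of Rademacher type $p$, every $n\in\N$ and every $f:\Cn\to E$,
$$\|f-\E_{\sigma_n}f\|_{L_p(\sigma_n;E)}^p\lesssim_pT_p(E)^p\sum_{i=1}^n\Theta_{\sigma_n}\big(\|\partial_if\|_E^{p/2}\big).$$
\end{theorem}

Fix $f$ and put $g_i=\|\partial_if\|_E^{p/2}$. Note that $g_i$ does not depend on the $i$-th coordinate. Choose a decomposition $(g_{i,k},b_{i,k})_{k=0}^K$ of each $g_i$ on $(\Cn,\sigma_n)$, padding with zeros so that $K$ is the same for all $i$, and write
$$W_i=\sum_{k=0}^K2^{-k}b_{i,k}^2,\qquad W=\sum_{i=1}^nW_i.$$
We also fix $\eta\in(0,\frac12]$, which will be a universal constant in the end.

\subsection{An adaptive random restriction}
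Let $x$ be uniform on $\Cn$ and let $U=(U_1,\ldots,U_n)$ be uniform on $[0,1]^n$ and independent of $x$. Time runs \emph{downwards}, through $j=K,K-1,\ldots,0$. At time $j$ each coordinate $i$ has an integer \emph{level} $\ell_i(j)\in[j,K]$, starting from $\ell_i(K)=K$. The levels determine
\begin{equation}\label{eq:v}
v_i(j)=\eta\,2^{j-\ell_i(j)}\qquad\text{and}\qquad S_j=\{i\in[n]:\ U_i<v_i(j)\}.
\end{equation}
We regard the coordinates outside $S_j$ as revealed, and we let $\mu_j$ be the uniform measure on the subcube $\{y\in\Cn:\ y_u=x_u\text{ for all }u\notin S_j\}$.

For $j\ge1$, call $i\in[n]$ \emph{idle} at time $j$ if
\begin{equation}\label{eq:idle}
\|g_{i,k}\|_{L_1(\mu_j)}\le\exp\big(-2^{k+j-\ell_i(j)}\big)\big(\|g_{i,k}\|_{L_2(\mu_j)}+b_{i,k}\big)\qquad\text{for all }\ \ell_i(j)\le k\le K,
\end{equation}
and \emph{active} otherwise. The levels are updated by
$$\ell_i(j-1)=\begin{cases}\ell_i(j)-1&\text{if $i$ is idle at time $j$},\\ \ell_i(j)&\text{if $i$ is active at time $j$}.\end{cases}$$
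Thus $v_i$ starts at $\eta$, is unchanged in an idle step and is halved in an active step. In particular, $S_K\supseteq\cdots\supseteq S_0$.

Let $\F_j$ be the $\sigma$-algebra generated by $S_K,\ldots,S_j$ and the revealed values $(x_u)_{u\notin S_j}$. It determines $\mu_j$ and all the levels at times $K,\ldots,j$, and also at time $j-1$ if $j\ge1$. Besides the law $\Pp$ of $(x,U)$, we use for each $i\in[n]$ the law $\Pp^i$ obtained by setting $U_i=0$, under which $i$ is never revealed. The corresponding expectation is $\E^i$.

An atom of $\F_j$ is described by requiring that $x$ lies in a given subcube and that each $U_u$ lies in a given interval, which is $[0,v_u(j))$ when $u\in S_j$. This gives the following three facts.
\begin{enumerate}
\item[(F1)] Under $\Pp$ and under each $\Pp^i$, the conditional law of $x$ given $\F_j$ and $U$ is $\mu_j$. For fixed $U$, the process up to time $j$ is a decision tree that reads the coordinates outside $S_j$.
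\item[(F2)] Under $\Pp$ and given $\F_j$, the variables $(U_u)_{u\in S_j}$ are independent, independent of $x$, and $U_u$ is uniform on $[0,v_u(j))$. The same holds under $\Pp^i$, except that $U_i=0$.
\item[(F3)] Every $\F_j$-measurable $Z\ge0$ satisfies $\E[\one_{\{i\in S_j\}}Z]=\E^i[v_i(j)Z]$.
\end{enumerate}

\subsection{Scalar estimates for the restriction}
Throughout this subsection $i\in[n]$ is fixed. We first show that activity at a high level is rare.

\begin{lemma}\label{lem:rare}
For every $u\in[n]$ and every integer $\ell\ge0$,
$$\Pp^i\{u\text{ is active at some time $j$ with }\ell_u(j)\ge\ell\}\le2e^{-2^\ell}.$$
\end{lemma}

\begin{proof}
Since $j\le\ell_u(j)$, the failure of \eqref{eq:idle} at such a time implies that $\int g_{u,k}\diff\mu_j>e^{-2^k}b_{u,k}$ for some $k\ge\ell$, necessarily with $b_{u,k}>0$. By (F1) and \eqref{eq:atoms}, $(\int g_{u,k}\diff\mu_j)_{j=K,\ldots,0}$ is a nonnegative martingale with mean at most $e^{-2^{k+1}}b_{u,k}$. Doob's maximal inequality bounds the probability in question by $\sum_{k\ge\ell}e^{-2^k}\le2e^{-2^\ell}$.
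\end{proof}

Next, the pieces of $g_i$ whose index exceeds the current level of $i$ remain sparse.

\begin{lemma}\label{lem:high}
If $0\le m\le\ell<k\le K$, then
$$\E^i\big[\one_{\{\ell_i(m)=\ell\}}\|g_{i,k}\|^2_{L_1(\mu_m)}\big]\le4\exp\big(-2^{m+k-\ell-1}\big)\,b_{i,k}^2.$$
\end{lemma}

\begin{proof}
Write $g=g_{i,k}$ and $b=b_{i,k}$. For $m<j\le K$, let $\mathcal B_j\in\F_j$ be the event that $\ell_i(j)=\ell+1$ and $i$ is idle at time $j$. These events are disjoint, and they cover $\{\ell_i(m)=\ell\}$ because $\ell<K$. Fix $j$ and let
$$S=\{u\in S_j:\ U_u<2^{m-j}v_u(j)\}.$$
Each $v_u$ is at most halved in one step, so $S\subseteq S_m$. Hence $\int g\diff\mu_m=\int\Av_Sg\diff\mu_m$, and Jensen's inequality together with (F1) gives
$$\E^i\big[\|g\|^2_{L_1(\mu_m)}\,\big|\,\F_j\big]\le\E^i\big[\|\Av_Sg\|^2_{L_2(\mu_j)}\,\big|\,\F_j\big].$$
By (F2), given $\F_j$ the set $S$ contains the elements of $S_j$ independently, each with probability at least $2^{m-j}$. On $\mathcal B_j$, condition \eqref{eq:idle} lets us apply Lemma~\ref{lem:restriction} on the subcube supporting $\mu_j$, with $\rho=2^{m-j}$, $a=2^{k+j-\ell-1}$ and $\|g\|_{L_2(\mu_j)}+b$ in place of $b$. So, on $\mathcal B_j$, the last display is at most
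$$\exp\big(-2^{m+k-\ell-1}\big)\big(\|g\|_{L_2(\mu_j)}+b\big)^2.$$
Finally, by (F1) and disjointness,
\[\sum_j\E^i\big[\one_{\mathcal B_j}(\|g\|_{L_2(\mu_j)}+b)^2\big]\le2\sum_j\E^i\big[\one_{\mathcal B_j}(g(x)^2+b^2)\big]\le4b^2.\qedhere\]
\end{proof}

The third estimate is a form of hypercontractivity for the adaptive process, and it holds for arbitrary functions.

\begin{lemma}\label{lem:low}
Let $0\le m\le K$ and let $\mathcal A$ be an event with $\Pp^i(\mathcal A)\le2e^{-2^m}$. Then every $g:\Cn\to\R$ satisfies
$$\E^i\Big[\one_{\mathcal A}\Big(\int g\diff\mu_m\Big)^2\Big]\lesssim\exp\big(-\eta2^{m-2}\big)\|g\|^2_{L_2(\sigma_n)}.$$
\end{lemma}

\begin{proof}
By (F1), integration against $\mu_m$ is a conditional expectation, so it contracts all $L_q$ norms. We may therefore assume that $m\ge2$, and we normalize $\|g\|_{L_2(\sigma_n)}=1$. Let $g^{\mathrm{low}}$ be the part of the Walsh expansion of $g$ with $|J|\le2^{m-2}$. For each integer $a\ge m-2$, let $g^a$ be the part with $2^a<|J|\le2^{a+1}$, and put
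$$R_a=\{u\in[n]:\ U_u<\eta2^{m-a-2}\}.$$
We estimate separately the three terms of
\begin{equation}\label{eq:three}
g=g^{\mathrm{low}}+\sum_{a\ge m-2}\Av_{R_a}g^a+\sum_{a\ge m-2}\big(g^a-\Av_{R_a}g^a\big).
\end{equation}

For the first term, Cauchy--Schwarz and \eqref{eq:bonami} give
$$\E^i\Big[\one_{\mathcal A}\Big(\int g^{\mathrm{low}}\diff\mu_m\Big)^2\Big]\le\Pp^i(\mathcal A)^{1/2}\|g^{\mathrm{low}}\|^2_{L_4(\sigma_n)}\le\sqrt2\,e^{-2^{m-1}}3^{2^{m-2}}\le\sqrt2\,e^{-2^{m-3}}.$$
This suffices because $\eta\le\frac12$.

For the other two terms we discard $\one_{\mathcal A}$. The sets $R_a$ depend only on $U$. Conditioning on $U$ and using Parseval's identity, we get
$$\E^i\Big(\int\sum_a\Av_{R_a}g^a\diff\mu_m\Big)^2\le\sum_a\sum_{2^a<|J|\le2^{a+1}}\Pp^i\{J\cap R_a=\varnothing\}\,\widehat g(J)^2\le\exp\big(-\eta2^{m-2}\big).$$

For the last term, suppose that $u\in R_a\setminus S_m$. By \eqref{eq:v},
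$$\eta2^{m-\ell_u(m)}=v_u(m)\le U_u<\eta2^{m-a-2}\le\eta.$$
It follows that $\ell_u(m)\ge a+3$ and that $v_u$ has been halved at least once. So $u$ was active at some time $j>m$, and $\ell_u(j)\ge\ell_u(m)\ge a+3$. Lemma~\ref{lem:rare} now shows that $\Pp^i\{u\in R_a\setminus S_m\}\le2e^{-2^{a+3}}$. We apply Lemma~\ref{lem:tree} for fixed $U$, and then Cauchy--Schwarz and \eqref{eq:bonami}:
\begin{align*}
\E^i\Big(\int(g^a-\Av_{R_a}g^a)\diff\mu_m\Big)^2&\le\sum_{u=1}^n\E^i\big[\one_{\{u\in R_a\setminus S_m\}}\partial_ug^a(x)^2\big]\le\sqrt2\,e^{-2^{a+2}}\sum_{u=1}^n\|\partial_ug^a\|^2_{L_4(\sigma_n)}\\
&\le\sqrt2\,e^{-2^{a+2}}\cdot3^{2^{a+1}}\cdot2^{a+1}\lesssim e^{-2^a}.
\end{align*}
Here we used $\sum_u\|\partial_ug^a\|^2_{L_2(\sigma_n)}\le2^{a+1}$ and $4-\log9>1$. By the triangle inequality in $L_2(\Pp^i)$, the last term of \eqref{eq:three} contributes at most a constant multiple of $(\sum_{a\ge m-2}e^{-2^{a-1}})^2\lesssim e^{-2^{m-2}}$.
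\end{proof}

\subsection{Proof of Theorem~\ref{thm:theta}}
Consider the $E$-valued martingale $M_j=\int f\diff\mu_j$. We shall bound its terminal value $M_0$, and then the cost of $f$ on the final subcube.

\begin{proposition}\label{prop:martingale}
We have $\big(\E\|M_0-\E_{\sigma_n}f\|_E^p\big)^{1/p}\lesssim_{p,\eta}T_p(E)\,W^{1/p}$.
\end{proposition}

\begin{proof}
H\"older's inequality gives $\|g\|_{L_{2/p}(\mu_m)}\le\|g\|_{L_1(\mu_m)}^{p-1}\|g\|_{L_2(\mu_m)}^{2-p}$. Applying it once more to the expectation, and using (F1), we get for every event $\mathcal A$ that
\begin{equation}\label{eq:interp}
\E^i\big[\one_{\mathcal A}\|g_{i,k}\|^2_{L_{2/p}(\mu_m)}\big]\le\Big(\E^i\big[\one_{\mathcal A}\|g_{i,k}\|^2_{L_1(\mu_m)}\big]\Big)^{p-1}b_{i,k}^{2(2-p)}.
\end{equation}
The same holds with $\E$ in place of $\E^i$.

Put $S_{K+1}=[n]$ and $M_{K+1}=\E_{\sigma_n}f$, and let $\F_{K+1}$ be trivial. Fix $0\le m\le K$ and condition on $\F_{m+1}$ and $U$. This determines $S_m$. The vector $M_m=\Av_{S_m}f(x)$ is then a function of the independent uniform signs $(x_i)_{i\in S_{m+1}\setminus S_m}$, with mean $M_{m+1}$. Its derivative in direction $i$ is $\int\partial_if\diff\mu_m$, and
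$$\Big\|\int\partial_if\diff\mu_m\Big\|_E^p\le\Big(\int g_i^{2/p}\diff\mu_m\Big)^p=\|g_i\|^2_{L_{2/p}(\mu_m)}.$$
Therefore \eqref{eq:ivv} yields
\begin{equation}\label{eq:step}
\E\|M_m-M_{m+1}\|_E^p\lesssim T_p(E)^p\sum_{i=1}^nI_{i,m},\qquad\text{where}\quad I_{i,m}=\E\big[\one_{\{i\in S_{m+1}\setminus S_m\}}\|g_i\|^2_{L_{2/p}(\mu_m)}\big].
\end{equation}

\smallskip
\noindent{\it The initial step $m=K$.} The set $S_K$ is independent of $x$ and contains the coordinates independently with probability $\eta$. By Lemma~\ref{lem:restriction}, $\E\|g_{i,k}\|^2_{L_1(\mu_K)}\le e^{-\eta2^{k+1}}b_{i,k}^2$. The triangle inequality, \eqref{eq:interp} and Cauchy--Schwarz then give
\begin{equation}\label{eq:first}
I_{i,K}\le\Big(\sum_{k=0}^Ke^{-(p-1)\eta2^k}b_{i,k}\Big)^2\lesssim_{p,\eta}W_i.
\end{equation}

\smallskip
\noindent{\it The steps $m<K$.} An element $i$ of $S_{m+1}$ can leave this set only if it is active at time $m+1$. In that case, by (F2), the events $\{i\in S_m\}$ and $\{i\notin S_m\}$ both have conditional probability $\frac12$ given $\F_{m+1}$, and they are decided by $U_i$. On the other hand, given $\F_{m+1}$, the quantity $\|g_i\|_{L_{2/p}(\mu_m)}$ is a function of $x$ and $(U_u)_{u\ne i}$, because $g_i$ does not depend on the $i$-th coordinate. So we may exchange the two events, and (F3) gives
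$$I_{i,m}=\E\big[\one_{\{i\in S_m\}}\one_{\{i\text{ active at time }m+1\}}\|g_i\|^2_{L_{2/p}(\mu_m)}\big]=\eta\sum_{\ell=m+1}^K2^{m-\ell}\,\E^i\big[\one_{\mathcal A_\ell}\|g_i\|^2_{L_{2/p}(\mu_m)}\big].$$
Here $\mathcal A_\ell$ is the event that $i$ is active at time $m+1$ and $\ell_i(m+1)=\ell_i(m)=\ell$. By Lemma~\ref{lem:rare}, $\Pp^i(\mathcal A_\ell)\le2e^{-2^m}$. Using Lemma~\ref{lem:low} for $k\le\ell$ and Lemma~\ref{lem:high} for $k>\ell$, we find that for every $k$,
$$\E^i\big[\one_{\mathcal A_\ell}\|g_{i,k}\|^2_{L_1(\mu_m)}\big]\lesssim\exp\big(-\eta2^{m+(k-\ell)_+-2}\big)b_{i,k}^2.$$
Let $\kappa=(p-1)\eta/16$. Since $2^{m+d}\ge\frac12(2^m+2^d)$ for $d\ge0$, \eqref{eq:interp} turns this into
$$\Big(\E^i\big[\one_{\mathcal A_\ell}\|g_{i,k}\|^2_{L_{2/p}(\mu_m)}\big]\Big)^{1/2}\lesssim e^{-\kappa2^m}e^{-\kappa2^{(k-\ell)_+}}b_{i,k}.$$
Summing over $k$ with the triangle inequality, we obtain
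\begin{equation}\label{eq:later}
I_{i,m}\lesssim2^me^{-2\kappa2^m}\sum_{\ell}\Big(\sum_{k=0}^K2^{(k-\ell)/2}e^{-\kappa2^{(k-\ell)_+}}\cdot2^{-k/2}b_{i,k}\Big)^2\lesssim_\kappa2^me^{-2\kappa2^m}W_i.
\end{equation}
The last step is Young's convolution inequality, as the sequence $(2^{d/2}e^{-\kappa2^{d_+}})_{d\in\mathbb Z}$ is summable.

The series $\sum_{m\ge0}(2^me^{-2\kappa2^m})^{1/p}$ converges. So the proposition follows from \eqref{eq:step}, \eqref{eq:first}, \eqref{eq:later} and the triangle inequality in $L_p(\Pp;E)$.
\end{proof}

\begin{proposition}\label{prop:remainder}
There is a universal constant $C_0$, independent of $\eta$, such that
$$\E\sum_{i\in S_0}\Theta_{\mu_0}(g_i)\le C_0\,\eta\,W.$$
\end{proposition}

\begin{proof}
By (F3), the left hand side equals $\eta\sum_i\E^i[2^{-\ell_i(0)}\Theta_{\mu_0}(g_i)]$. On the event $\{\ell_i(0)=\ell\}$ we decompose $g_i$ on the subcube supporting $\mu_0$ by shifting the indices. Namely, take
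$$g'_0=\sum_{k\le\ell+4}g_{i,k},\qquad b_0'=e^2\|g_0'\|_{L_2(\mu_0)},$$
and, for $1\le d\le K-\ell-4$,
$$g'_d=g_{i,\ell+4+d},\qquad b'_d=\max\big\{\|g'_d\|_{L_2(\mu_0)},\ e^{2^{d+1}}\|g'_d\|_{L_1(\mu_0)}\big\}.$$
By Cauchy--Schwarz, $\|g_0'\|^2_{L_2(\mu_0)}\le2^{\ell+5}\sum_k2^{-k}\|g_{i,k}\|^2_{L_2(\mu_0)}$. Hence, on this event,
$$2^{-\ell}\Theta_{\mu_0}(g_i)\lesssim\sum_{k=0}^K2^{-k}\|g_{i,k}\|^2_{L_2(\mu_0)}+\sum_{k>\ell+4}2^{-k}\exp\big(2^{k-\ell-2}\big)\|g_{i,k}\|^2_{L_1(\mu_0)}.$$
The first sum does not involve $\ell$, and its $\Pp^i$-expectation is at most $W_i$ by (F1). For the second sum we split according to the value of $\ell_i(0)$ and use Lemma~\ref{lem:high} with $m=0$. Its expectation is at most
\[4\sum_{k=0}^K2^{-k}b_{i,k}^2\sum_{0\le\ell<k-4}\exp\big(2^{k-\ell-2}-2^{k-\ell-1}\big)\lesssim W_i.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
Fix $N\in\N$. Let $\Gamma$ be the least constant such that
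\begin{equation}\label{eq:gamma}
\|f-\E_{\sigma_n}f\|_{L_p(\sigma_n;E)}\le\Gamma\Big(\sum_{i=1}^n\Theta_{\sigma_n}\big(\|\partial_if\|_E^{p/2}\big)\Big)^{1/p}
\end{equation}
for all $n\le N$ and $f:\Cn\to E$. It is finite by \eqref{eq:ivv}, because Lemma~\ref{lem:theta}(iii) gives
$$\|\partial_if\|^p_{L_p(\sigma_n;E)}=\|g_i\|^2_{L_2(\sigma_n)}\le2^n\|g_i\|^2_{L_1(\sigma_n)}\lesssim2^N\Theta_{\sigma_n}(g_i).$$

Take $\eta=\min\{\frac12,\frac1{4C_0}\}$ and run the process for a function $f:\Cn\to E$ with $n\le N$. The restriction of $f$ to the support of $\mu_0$ is a function on a cube of dimension $|S_0|\le N$. Its mean is $M_0$, and its derivatives are the restrictions of $\partial_if$ for $i\in S_0$. Applying \eqref{eq:gamma} to this restriction, and then Proposition~\ref{prop:remainder}, we get
$$\big(\E\|f(x)-M_0\|_E^p\big)^{1/p}\le\Gamma\Big(\E\sum_{i\in S_0}\Theta_{\mu_0}(g_i)\Big)^{1/p}\le\Gamma\,(W/4)^{1/p}\le\tfrac12\Gamma\,W^{1/p}.$$
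Combined with Proposition~\ref{prop:martingale}, this shows that
$$\|f-\E_{\sigma_n}f\|_{L_p(\sigma_n;E)}\le\big(c_pT_p(E)+\tfrac12\Gamma\big)W^{1/p},$$
where $c_p$ depends only on $p$. Taking the infimum over the decompositions, we conclude that $\Gamma\le c_pT_p(E)+\frac12\Gamma$. Thus $\Gamma\le2c_pT_p(E)$, whatever the value of $N$.
\end{proof}

\section{Influence inequalities in metric spaces}\label{sec:metric}

We adapt the semigroup proof of \eqref{eq:tal} from \cite{CL12} by differentiating the distance between two correlated points. This produces a mixed second difference of $d_\MM^p$, which is controlled by a four-point inequality.

\begin{proposition}\label{prop:quad}
Let $p\in[1,2]$ and $Q\in(0,\infty)$. Suppose that all points $a,a',b,b'$ of a metric space $\MM$ satisfy
\begin{equation}\label{eq:quad}
d_\MM(a,b')^p+d_\MM(a',b)^p-d_\MM(a,b)^p-d_\MM(a',b')^p\le Q\,d_\MM(a,a')^{p/2}d_\MM(b,b')^{p/2}.
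\end{equation}
Then $\MM$ has Talagrand type $(p,\psi_{p,1})$ with a constant $\tau$ such that $\tau^p\lesssim Q$.
\end{proposition}

\begin{proof}
Given $f:\Cn\to\MM$, put $g_i=(\mathfrak d_if)^{p/2}$, $F(x,y)=d_\MM(f(x),f(y))^p$ and
$$G(\rho)=\int_{\Cn\times\Cn}F(x,y)\prod_{u=1}^n(1+\rho x_uy_u)\diff\sigma_{2n}(x,y),\qquad\rho\in[0,1].$$
Then $G(1)=0$, and $G(0)$ is the left hand side of \eqref{eq:taltype}. Moreover,
$$-G'(\rho)=\sum_{i=1}^n\int_{\Cn\times\Cn}\big(-x_iy_iF(x,y)\big)\prod_{u\ne i}(1+\rho x_uy_u)\diff\sigma_{2n}(x,y).$$
In the $i$-th term, fix all variables except $x_i$ and $y_i$. Let $a,a'$ be the values of $f(x)$ for $x_i=1,-1$, and let $b,b'$ be the values of $f(y)$ for $y_i=1,-1$. The average of $-x_iy_iF(x,y)$ over $x_i,y_i$ is a quarter of the left hand side of \eqref{eq:quad}. It is therefore at most $2^{p-2}Qg_i(x)g_i(y)\le Qg_i(x)g_i(y)$. The remaining product is nonnegative, and $g_i$ does not depend on the $i$-th coordinate, so \eqref{eq:bonami} gives
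$$-G'(\rho)\le Q\sum_{i=1}^n\sum_{J\subseteq[n]}\rho^{|J|}\widehat{g_i}(J)^2\le Q\sum_{i=1}^n\|g_i\|^2_{L_{1+\rho}(\sigma_n)}.$$
Integrate over $\rho\in[0,1]$ and apply parts (iii) and (i) of Lemma~\ref{lem:theta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
For $p=1$, the triangle inequality bounds the left hand side of \eqref{eq:quad} by $2\min\{d_\MM(a,a'),d_\MM(b,b')\}$. So \eqref{eq:quad} holds with $Q=2$ in every metric space. For $p=2$ and $Q=2$, \eqref{eq:quad} is Reshetnyak's quadruple comparison, which holds in every CAT(0) space \cite[Proposition~2.4]{Stu03}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Rademacher type $p$ implies Talagrand type $(p,\psi_{p,1})$ by Theorem~\ref{thm:orlicz} and the triangle inequality if $p>1$, and by Theorem~\ref{thm:metric} if $p=1$. For the converse, apply \eqref{eq:taltype} to $f(x)=\sum_ix_iz_i$ and use Jensen's inequality in $y$.

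For the last assertion, choose points $a,b$ at distance $2r>0$. Let $f$ equal $a$ at $(1,\ldots,1)$ and $b$ elsewhere. The left hand side of \eqref{eq:taltype} is at least $(2r)^p2^{-n}$, and $\mathfrak d_if=r\one_{A_i}$ for a set $A_i$ of measure $2^{1-n}$. Hence $\|\one_{A_i}\|_{L_\psi(\sigma_n)}>\tau^{-1}(n2^n)^{-1/p}$, which implies that
$$\psi\big(\tau(n2^n)^{1/p}\big)>2^{n-1}\qquad\text{for every }n\in\N.$$
Since $\psi$ is nondecreasing, it follows that $\psi(t)\gtrsim_\tau t^p/\log t$ for large $t$.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:remarks}

\subsection{Hyperbolic groups and manifolds}
Theorems~11 and~12 of \cite{CE23} give Talagrand type $(2,\psi_{2,1-\varepsilon})$ for Gromov hyperbolic groups and for complete simply connected manifolds of pinched negative curvature. Both now hold with $\varepsilon=0$. For groups, the argument of \cite{CE23} applies unchanged: by \cite{Ost14}, a hyperbolic group embeds bi-Lipschitzly in James' nonreflexive space of type $2$ \cite{Jam78}, where Theorem~\ref{thm:orlicz} is available. For manifolds, Theorem~\ref{thm:metric} needs only nonpositive curvature, and its constant does not depend on the dimension.

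\subsection{Enflo type and Talagrand type}
Our results do not cover all metric spaces that satisfy a Poincar\'e inequality on the cube. The proof of Theorem~\ref{thm:theta} uses type only through \eqref{eq:ivv}, but it also uses the linear structure to average $f$ over subcubes. Proposition~\ref{prop:quad} needs no averaging, but it assumes \eqref{eq:quad}. We have not been able to decide the following.

\begin{question}
Let $p\in(1,2]$. Does every metric space of Talagrand type $(p,t\mapsto t^p)$, and in particular every metric space of Enflo type $p$, have Talagrand type $(p,\psi_{p,1})$?
\end{question}

\subsection{The dependence on $p$}
The constant that we obtain in \eqref{eq:orlicz} tends to infinity as $p\to1$, because of the exponent $p-1$ in \eqref{eq:interp}. In view of Theorem~\ref{thm:metric}, this may be an artifact of the proof.

\begin{question}
Does \eqref{eq:orlicz} hold with a constant that is independent of $p\in[1,2]$?
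\end{question}

\end{document}
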